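\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{The mobility edge of very sparse Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

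\begin{abstract}
We locate the Anderson transition for the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ with $d=(\log n)^{a+o(1)}$ and $1/2<a<1$. Consider the eigenvectors of the $n^\rho$ largest eigenvalues, where $0<\rho<1$. If $\rho<1/(2a)$, almost all of them are localized on a single star. If $\rho>1/(2a)$, almost all of them are spread over $n^{\gamma+o(1)}$ vertices, where $\gamma=(2a\rho-1)/(2a-1)$. Thus the mobility edge lies far outside the support of the semicircle law, and it borders a delocalized but nonergodic phase. We compute the exponents of all $\ell^q$ norms, $0<q\le\infty$, in both phases. The proof rests on matching upper and lower bounds for the decay of approximate eigenvectors, and on a Wegner estimate with optimal exponent down to the scale $n^{-1+\eps}$.
\end{abstract}

\section{Introduction}

This paper determines which eigenvectors of a very sparse random graph are localized in the tail of its spectrum, and how far the others spread.

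Let $A$ be the adjacency matrix of $G(n,d/n)$. Benaych-Georges, Bordenave and Knowles \cite{BBK1,BBK2} showed that its extreme eigenvalues change character at $d\asymp\log n$; the crossover itself is analysed in \cite{ADK1,TY}. For $d\gg\log n$ the nontrivial spectrum is asymptotically $[-2\sqrt d,2\sqrt d]$. For $d\ll\log n$, vertices of large degree, which we call \emph{hubs}, create a tail of eigenvalues that extends far beyond this interval. One then wants to know whether each of these eigenvalues belongs to one hub, or whether tunnelling through the graph mixes many hubs.

Alt, Ducatez and Knowles studied this question for $\sqrt{\log n}\log\log n\ll d\lesssim\log n$. They proved in \cite{ADK2} that an eigenvector in the tail is a superposition of profiles centred at hubs, so that the $k$-th eigenvector occupies at most $kn^{o(1)}$ vertices. In \cite{ADK4} they proved localization at one hub for all $k\le n^{\rho}$ when $\rho<1/24$, the Perron eigenvector excepted. See \cite{ADK3,HM} for the extreme edge. These works leave open whether many hubs can mix. For $d\asymp\log n$, Tarzia \cite{Tar} predicted that they do beyond $k=n^{1/2}$. Related rigorous results concern resonant delocalization on trees \cite{AW}, mobility edges for L\'evy matrices \cite{ABL} and for the Anderson model on random regular graphs \cite{LL}, and nonergodic states in Rosenzweig--Porter models \cite{vSW,CEH}.

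We answer the question for $d=(\log n)^{a+o(1)}$ with $1/2<a<1$. The answer has the following heuristic explanation. An eigenvalue of index $k=n^\rho$ has size $d^{\beta+o(1)}$, where $\beta=1/(2a)$. Two hubs are at distance $r$ with probability about $d^r/n$, and their tunnelling amplitude is then about $d^{-\beta r}$. Hence the amplitude exceeds $t\ge n^{-\beta}$ with probability about $t^{-1/\beta}/n$. The typical amplitude $n^{-\beta}$ exceeds the level spacing $n^{-\rho}$ when $\rho>\beta$. In that case, an energy window of width $\Gamma$ contains $n^\rho\Gamma$ hubs, and a given hub couples to one of them with amplitude $\Gamma$ as long as $n^{\rho-1}\Gamma^{1-1/\beta}\ge1$. The largest such window contains $n^{(\rho-\beta)/(1-\beta)}$ hubs. The threshold $\rho=\beta$ is what Mott's criterion, in the form used in \cite{Tar}, gives when extrapolated to our regime. The number of hubs is not the one given by Fermi's golden rule. It agrees with the prediction of Biroli and Tarzia \cite{BT} for a Rosenzweig--Porter ensemble with independent heavy-tailed entries.

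Our main contributions are the following.
\begin{enumerate}
\item We prove that the transition takes place at $\rho=\beta$, and that the eigenvectors on the delocalized side have fractal dimension $(\rho-\beta)/(1-\beta)$.
\item We compute the whole multifractal spectrum on both sides of the transition.
\item We prove a Wegner estimate with the optimal exponent on all scales above $n^{-1+\eps}$, although the entries of $A$ take only two values. This includes scales far below the level spacing.
\end{enumerate}

\section{Main results}

Let $\GG=G(n,d/n)$, with vertex set $[n]$ and adjacency matrix $A$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $A$, and $w_1,\dots,w_n$ any corresponding real orthonormal eigenbasis. We write $e_x$ for the standard basis vectors, $u_x=Ae_x$ for the indicator of the neighbours of $x$, and $D_x$ for the degree of $x$. A norm without subscript is the Euclidean norm or its operator norm. \emph{High probability} means probability $1-o(1)$. An event holds with \emph{overwhelming probability} (w.o.p.) if it has probability $1-O(n^{-\nu})$ for every fixed $\nu$.

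Throughout the paper we assume that
\begin{equation}\label{ass}
d=(\log n)^{a+o(1)}\quad\text{for a fixed } a\in(1/2,1),
\end{equation}
and we set
\[
\beta=\frac1{2a}\in(1/2,1),\qquad E_*=\sqrt{\frac{\log n}{\log((\log n)/d)}},\qquad \rho(E)=1-\frac{E^2}{E_*^2}.
\]
It is known (see Section \ref{sec:prelim}) that for fixed $\rho\in(0,1)$, with high probability,
\begin{equation}\label{location}
\lambda_{\lfloor n^\rho\rfloor}=(1+o(1))E_*\sqrt{1-\rho}.
\end{equation}

\begin{theorem}\label{thm:dim}
Fix $\rho\in(0,1)$, $q\in(0,\infty]$ and $\eps>0$, and let
\[
\gamma=\Bigl(\frac{\rho-\beta}{1-\beta}\Bigr)_+ .
\]
There is $c>0$ such that, with high probability, all but at most $n^{\rho-c}$ of the indices $k\le n^\rho$ satisfy
\[
\biggl|\frac{\log\|w_k\|_q}{\log n}-\gamma\Bigl(\frac1q-\frac12\Bigr)-(1-\gamma)\Bigl(\frac1q-\beta\Bigr)_+\biggr|\le\eps .
\]
\end{theorem}

In particular $\|w_k\|_\infty^2=n^{-\gamma+o(1)}$ for almost all $k\le n^\rho$. Using also one value $q\in(2a,2)$, we find for these $k$ that every set of at most $n^{\gamma-\eps}$ vertices carries $\ell^2$ mass $o(1)$, while some set of at most $n^{\gamma+\eps}$ vertices carries mass $1-o(1)$. For $\rho<\beta$ we can identify the eigenvectors.

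\begin{theorem}\label{thm:loc}
Fix $\rho\in(0,\beta)$. There is $c>0$ such that, with high probability, for all but at most $n^{\rho-c}$ of the indices $k\le n^\rho$ there are a vertex $x$ and a sign with
\[
\Bigl\|w_k\pm\frac1{\sqrt2}\Bigl(e_x+\frac{u_x}{\sqrt{D_x}}\Bigr)\Bigr\|=o(1).
\]
\end{theorem}

\begin{remark}
By \eqref{location}, the mobility edge is at
\[
E_c=E_*\sqrt{1-\beta}\sim\sqrt{\frac{2a-1}{2a(1-a)}\,\frac{\log n}{\log\log n}},
\]
and the fractal dimension at an energy $\lambda\asymp E_*$ is $(1-\lambda^2/E_c^2)_+$. It decreases continuously from $1$ to $0$.
\end{remark}

Let $\cN(E,\eta)$ be the number of eigenvalues of $A$ in $[E-\eta,E+\eta]$.

\begin{theorem}\label{thm:wegner}
Fix $\kappa,\eps>0$. Uniformly in $\kappa E_*\le E\le E_*$ and $n^{-1+\eps}\le\eta\le n^{-\eps}$, for large $n$,
\[
\E\,\cN(E,\eta)\le n^{\rho(E)+\eps}\eta,\qquad\text{and w.o.p.}\qquad \cN(E,\eta)\le n^\eps\bigl(n^{\rho(E)}\eta+1\bigr).
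\]
\end{theorem}

\begin{remark}
By \eqref{location}, the exponent $\rho(E)$ cannot be lowered. Theorems \ref{thm:dim} and \ref{thm:loc} concern all but a polynomially small fraction of the eigenvectors, whereas the result of \cite{ADK4} for $\rho<1/24$ concerns every nontrivial one. We do not treat $a\le1/2$, $a=1$, or energies $o(E_*)$.
\end{remark}

\subsection{Overview of proofs}

Section \ref{sec:vectors} contains two estimates that hold for all vectors at once. Together they say that the ordered entries of an approximate eigenvector decay with exponent $\beta$ away from the hubs. In Section \ref{sec:wegner} we prove Theorem \ref{thm:wegner}. Deleting one edge at a suitable distance from a hub moves its self-energy by a diffuse amount of a prescribed size, and double counting then compares two successive scales. In Section \ref{sec:deloc} we use the lower bound on the decay to show that the columns of the resolvent are far from every subspace of small dimension. This yields a self-consistent upper bound on $\|w_k\|_\infty$. In Section \ref{sec:end} we combine the upper bound on the decay with Section \ref{sec:wegner} to bound a fractional moment of the resolvent, and we deduce Theorems \ref{thm:dim} and \ref{thm:loc}.

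\section{Preliminaries}\label{sec:prelim}

Fix $\kappa\in(0,1)$ and $0<\tau\le\kappa^2/20$. From now on $E\in[\kappa E_*,E_*]$, and
\[
\cD=\{z=E+\mathrm i\eta:\ \kappa E_*\le E\le E_*,\ n^{-1+\tau}\le\eta\le n^{-\tau}\}.
\]
All estimates are uniform in $z\in\cD$, and $n$ is large. Constants $c,C>0$ may depend on fixed parameters, except that $C$ in an exponent $C\eps$ does not depend on $\eps$. We shall often use that
\[
E=d^{\beta+o(1)},\qquad \log n=E^2d^{o(1)}\ll dE,\qquad C^{\log n/\log d}=n^{o(1)}.
\]

Binomial estimates give $\P(D_x\ge sE_*^2)=n^{-s+o(1)}$ for fixed $s>0$. For small fixed $\eps>0$ we define the sets of hubs
\[
\cV=\{x:D_x\ge(1-\eps)E^2\}\ \subset\ \cV^+=\{x:D_x\ge\kappa^2E_*^2/2\},\qquad\text{so that}\quad \E|\cV|\le n^{\rho(E)+2\eps}.
\]
A vertex is \emph{regular} if its degree lies in $[d/2,2d]$.

We use three results from the literature, stated here under \eqref{ass}.
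\begin{itemize}
\item[(A)] \cite[Theorem 1.7]{ADK2}. With high probability $\lambda_{k+1}^2$ is $1+o(1)$ times the $k$-th largest degree, for all $k$ for which that degree is at least $\kappa E_*^2$. With a second moment count of the degrees, this gives \eqref{location}; see also \cite{BBK2}.
\item[(B)] \cite[Corollary 1.6]{ADK2}. With high probability, for each unit eigenvector $w$ with eigenvalue $\lambda\in[\kappa E_*,E_*]$ there is a set $\mathcal W$ of vertices of degree $(1+o(1))\lambda^2$ with $\sum_{x\in\mathcal W}w(x)^2=1/2+o(1)$.
\item[(C)] \cite[Theorem 1.1]{LLV}. For $r\ge1$ the following holds with probability at least $1-n^{-r}$. If $A_0$ is obtained by deleting all edges incident to a set of at most $10n/d$ vertices, and has degrees at most $2d$, then $\|A_0-\E A\|\le Cr^{3/2}\sqrt d$.
\end{itemize}
Freedman's inequality for the edge-exposure martingale also gives the following.
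\begin{itemize}
\item[(D)] A function of $\GG$ that changes by at most $n^{1/10}$ when one edge is added is w.o.p.\ within $n^{2/3}$ of its mean.
\end{itemize}

\begin{lemma}\label{lem:graph}
For fixed $K$ the following hold w.o.p.
\begin{enumerate}
\item[(i)] All degrees are at most $\log n$, at most $ne^{-cd}$ vertices are irregular, and $|\cV^+|\le n^{1-4\tau}$.
\item[(ii)] Every ball of radius $K$ contains fewer than $m_0:=\lceil \log n\log d/d\rceil$ irregular vertices.
\item[(iii)] Every set of $s\le n/d^{10}$ vertices spans at most $\frac54s+\log d$ edges.
\item[(iv)] Two distinct vertices are joined by $O(\log d)$ paths of length at most three.
\end{enumerate}
\end{lemma}

Note that $m_0=d^{2\beta-1+o(1)}\le Ed^{-c}$.

\begin{proof}
Part (i) follows from binomial tail bounds and (D). If (ii) fails, some tree with $s\le Km_0+1=o(d)$ vertices contains $m_0$ irregular vertices. The expected number of trees on $s$ vertices is at most $n(ed)^s$. The numbers of neighbours outside the tree are independent, and for an irregular vertex this number lies outside $[d/2,3d/2]$. So the probability is at most $\sum_s n(2ed)^se^{-cdm_0}\le n^{1-c'\log d}$.

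The probability that (iii) fails for a given $s$ is at most
\[
(en/s)^s(2sd/n)^{5s/4+\log d}\le d^{-s}(2sd/n)^{\log d},
\]
which is smaller than any power of $n$. For (iv), apply (iii) to the union of the paths. If there are $m$ common neighbours, we get $2m$ edges on $m+2$ vertices. If the paths of length three have $m$ middle edges, with $s\le2m$ endpoints, we get at least $m+s$ edges on $s+2$ vertices. In both cases $m=O(\log d)$.
\end{proof}

Let $G=(A-z)^{-1}$. Let $\GG^{(X)}$ be the graph with the vertices of $X$ deleted, and $G^{(X)}$ its resolvent, extended by zero. When $|X|$ is bounded, $\GG^{(X)}$ is again an Erd\H{o}s--R\'enyi graph, and all our arguments apply to it with the same $\cD$. With $R=G^{(x)}$, Schur's formula gives
\begin{equation}\label{schur}
G_{xx}=\frac{-1}{z+u_x^TRu_x},\qquad G_{ij}=R_{ij}+\frac{G_{ix}G_{xj}}{G_{xx}},\qquad Gf=Rf+(Gf)_x(e_x-Ru_x).
\end{equation}
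Let $\Pi_\eta$ be the spectral projection of $A$ on $[E-\eta,E+\eta]$. For real $f$,
\begin{equation}\label{ward}
\im f^TGf=\eta\|Gf\|^2,\qquad \|\Pi_\eta e_x\|^2\le2\eta\im G_{xx}.
\end{equation}
These identities show that $G-G^{(x)}$ has trace norm at most $1/\eta$.

Given $\GG^{(x)}$ and $D_x=D\le\log n$, the neighbours of $x$, listed in random order, have density at most $1+n^{-1/2}$ with respect to $D$ independent uniform vertices. We use this to pass to independent samples in upper bounds.

\section{Decay of approximate eigenvectors}\label{sec:vectors}

We write $f_X$ for the restriction of a vector $f$ to $X$.

\begin{proposition}\label{prop:lp}
Fix $p\in(2a,2]$ and a small $\eps>0$. W.o.p., for all $E$, all $\zeta\in\C$ with $|\zeta-E|\le1$, and all $w\in\C^n$,
\[
\|w\|_p\le d^C\bigl(\|(A-\zeta)w\|_p+\|w_\cV\|_p\bigr).
\]
\end{proposition}

\begin{proof}
Let $B=\{x:D_x>2d\}$. Let $A_0=A_{B^cB^c}$ and $U=A_{B^cB}$, extended by zero, and let $P$ be the orthogonal projection on constant vectors. By (C) with $r=\log d$, we have $\|A_0-dP\|\le d^{1/2+o(1)}$. Also $\|A_0-dP\|_{1\to1}\le3d$. The Riesz--Thorin theorem gives
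\[
\|A_0-dP\|_{p\to p}\le d^{1/p+o(1)}\le Ed^{-c}.
\]
Since $(dP-\zeta)^{-1}=P/(d-\zeta)-(1-P)/\zeta$, a Neumann series shows that $G_0=(A_0-\zeta)^{-1}$ has norm $O(1/E)$ on $\ell^p$.

Put $f=(A-\zeta)w$ and $Q=A_{BB}-\zeta-U^TG_0U$. Then
\[
w_{B^c}=G_0(f_{B^c}-Uw_B),\qquad Qw_B=f_B-U^TG_0f_{B^c}.
\]
All operators here have norm at most $d^C$. It therefore suffices to show that the block of $Q$ indexed by $B'=B\setminus\cV$ has a bounded inverse on $\ell^p$. For a constant $K$, expand
\[
Q=A_{BB}-\zeta+\sum_{k<K}\zeta^{-k-1}M_k-\zeta^{-K}U^TG_0A_0^KU,\qquad M_k=U^TA_0^kU .
\]
For $k\le K$, a vector $A_0^kUv$ is supported on at most $ne^{-cd}$ vertices. By H\"older's inequality, $P$ contracts such vectors by a factor $e^{-c'd}$. Hence $\|A_0^kUv\|_p\le d^{k/p+o(1)}\|Uv\|_p$, and the last term of $Q$ has norm at most $1$ when $K$ is large enough.

The same bound with $p=2$ shows that the entries of $M_k$ on $B'$ are at most $E^2d^{k/2+o(1)}$. So the diagonal of $\zeta^{-k-1}M_k$ is $o(E)$ for $k\ge1$. By Lemma \ref{lem:graph}(ii), each row of $A_{BB}$ and of $M_k$ has at most $m_0=o(E)$ nonzero entries. For $k\ge3$, the absolute row sums of $\zeta^{-k-1}M_k$ are thus at most
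\[
m_0E^{1-k}d^{k/2+o(1)}=E(\sqrt d/E)^{k-2}d^{o(1)}=o(E).
\]
By Lemma \ref{lem:graph}(iv), the off-diagonal entries of $M_0$ are $O(\log d)$. Those of $M_1$ and $M_2$ on $B'$ are $O(E^2\log d)$. Indeed, after the first step of a walk from $x$ to $x'\ne x$, what remains is a path of length at most three, except for the $O(d\log d)$ walks of the form $x,y,y',y,x'$. So these off-diagonal parts also contribute $o(E)$ to the absolute row sums.

All these matrices are symmetric. By the Schur test, the block of $Q$ on $B'$ differs by $o(E)$ in norm from the diagonal matrix with entries $-\zeta+(M_0)_{xx}/\zeta$. These entries have modulus at least $\eps E/2$, because $(M_0)_{xx}\le(1-\eps)E^2$.
\end{proof}

The opposite estimate uses expansion to propagate large coordinates, an idea familiar from the study of almost null vectors of sparse matrices; see for instance \cite{LLTTY}. Here we need the exact exponent.

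\begin{proposition}\label{prop:tail}
W.o.p., for all $E$, every unit vector $\varphi\in\C^n$ with $\|(A-E)\varphi\|\le n^{-1/2}$ has at least $n/d^{12}$ entries of modulus at least $n^{-\beta-o(1)}\|\varphi_\cV\|_\infty^{1-2\beta}$.
\end{proposition}

\begin{proof}
Say that $(s,t)$ is \emph{attained} if there is a set $S$ of $s$ vertices of degree at least $d/2$ on which $|\varphi|\ge t$. We claim that if $(s,t)$ is attained, $s\le n/d^{12}$ and $st^2\ge9/n$, then some $(s',t')$ is attained with
\begin{equation}\label{step}
s'/s\ge d^{1-o(1)},\qquad t'\ge t(s/s')^{\beta+o(1)}.
\end{equation}

Call a neighbour $y$ of $x\in S$ \emph{usable} if $y$ and all its neighbours other than $x$ are regular. By Lemma \ref{lem:graph}(ii) and (iv), only $O(m_0\log d)=o(d)$ neighbours of $x$ are not usable. Choose $\lceil d/3\rceil$ usable neighbours of each $x\in S$, and let $Y$ be the set of chosen vertices outside $S$. The set $S\cup Y$ spans at least $sd/6$ edges, so $|Y|\ge sd/10$ by Lemma \ref{lem:graph}(iii).

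For $y\in Y$ fix a vertex $x(y)\in S$ that chose it. With $f=(A-E)\varphi$,
\[
t\le|f_y|+E|\varphi_y|+\sum_{l\sim y,\ l\ne x(y)}|\varphi_l|.
\]
The first term is at least $t/3$ for at most $s$ vertices $y$. For every other $y$, either $|\varphi_y|\ge t/(3E)$, or there is a power of two $m\le2d$ such that $m$ terms of the sum are at least $t/(Cm\log d)$. The same alternative, with the same $m$, holds on a set $Y'\subset Y$ with $|Y'|\ge csd/\log d$.

In the first alternative, $Y'$ proves \eqref{step}. In the second, choose $m$ such vertices $l$ for each $y\in Y'$, and let $L$ be the set of all of them. They are regular. Each $y\in Y'$ has $m+1$ chosen edges into $S\cup L$, and an edge counted twice has both ends in $L$. By Lemma \ref{lem:graph}(iii),
\[
(m+1)|Y'|\le\tfrac54(s+|Y'|+2|L|)+2\log d,
\]
so $|L|\ge m|Y'|/4$. Since $m\le(2md)^{1/2}$ and $\beta>1/2$, the set $L$ proves \eqref{step}.

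Proposition \ref{prop:lp} with $p=2$ gives $\|\varphi_\cV\|\ge d^{-C}$. Ordering the entries of $\varphi_\cV$, we find an attained pair with $st^2\ge d^{-C}$ and $t\le\|\varphi_\cV\|_\infty$. Iterate \eqref{step} until the set has more than $n/d^{12}$ elements. This is allowed because the quantity $st^2$ stays above $n^{1-2\beta-o(1)}\ge9/n$. The final level is at least $t(s/n)^{\beta+o(1)}\ge n^{-\beta-o(1)}t^{1-2\beta}$.
\end{proof}

\section{Anticoncentration of the self-energy and proof of Theorem \ref{thm:wegner}}\label{sec:wegner}

Call $z\in\cD$ \emph{admissible} if w.o.p.
\begin{equation}\label{adm}
\frac1n\sum_{k:\,|\lambda_k-E|\le1}\frac1{|\lambda_k-z|}=O(n^{-\tau/2}).
\end{equation}
By interlacing, deleting a vertex changes the left-hand side by $O(1/(n\eta))$. So \eqref{adm} passes to graphs with boundedly many vertices deleted. We shall see in Section \ref{sec:boot} that every $z\in\cD$ is admissible.

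The following weighted estimate is the heart of this section.

\begin{proposition}\label{prop:wegner}
There is $c_0>0$ such that for every $\eps>0$ there is $C_0$ with the following property. Let $z$ be admissible, let $S\subset[n]$ be deterministic with $d\le|S|\le\log n$, and let $i\in S$. Put $u=\one_S$ and $\Sigma=u^TGu$. Then, for every fixed $\nu$ and uniformly over sets $\cA$ of graphs,
\[
\E\,\frac{\one_\cA}{|z+\Sigma|}\le n^\eps\,\P(\cA^+)+O(n^{-\nu}).
\]
Here $\cA^+$ is the set of graphs $\wt\GG$ obtained from some $\GG\in\cA$ by deleting at most $C_0$ edges in such a way that the resolvents satisfy
\begin{equation}\label{close}
\|\wt G-G\|\le n^{-c_0}/\eta,\qquad\|(\wt G-G)e_i\|\le n^{-c_0}\|Ge_i\|.
\end{equation}
\end{proposition}

\subsection{Typical diagonal entries}

We first show that the numbers $G_{jj}$ are diffuse on some polynomial scale. The use of a Bernoulli decomposition together with Sperner's theorem follows \cite{AGKW}. A different anticoncentration argument on growing balls appears in \cite{ADK4}.

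\begin{lemma}\label{lem:typ}
There is $c_1\in(0,\tau/5]$ such that, for admissible $z$, w.o.p.\ there is a set $\cT$ of at least $(1-e^{-cd})n$ regular vertices with the following properties.
\begin{enumerate}
\item[(i)] For $j\in\cT$ we have $|G_{jj}+1/E|\le1/(4E)$ and $\im G_{jj}\le n^{-c_1}$.
\item[(ii)] Any disc of radius $\ell\ge n^{-c_1}$ contains $G_{jj}$ for at most $n^{1+o(1)}\ell$ indices $j\in\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0=\lfloor\tau\log n/(10\log\log n)\rfloor$. Call $j$ \emph{tame} if it is regular, the ball $B_{r_0+1}(j)$ is a tree whose vertices have degree at most $E^2/20$ in $\GG$, and its last level has at most $(2d)^{r_0+1}$ vertices. On this tree define $h_v=1/E$ at depth $r_0$, and at smaller depths
\[
h_v=\Bigl(E-\sum_{v'\text{ child of }v}h_{v'}\Bigr)^{-1}.
\]
By induction $1/E\le h_v\le10/(9E)$, and the map $s\mapsto1/(E-s)$ is used only on an interval where its slope lies in $[E^{-2},2E^{-2}]$. Write $h(j)$ for the value at the root.

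\emph{Step 1: comparison with the tree.} For tame $j$ let $\varphi=(A|_{B_{r_0}(j)}-E)^{-1}e_j$. Then $\varphi_j=-h(j)$ and $\|\varphi\|\le2/E$, and the entries of $\varphi$ at depth $r_0$ have modulus at most $(2/E)^{r_0+1}$. The vector $\chi=(A-z)\varphi-e_j$ is supported in $B_{r_0+1}(j)$, and
\[
\|\chi\|\le\eta+(8d/E^2)^{(r_0+1)/2}\le n^{-c},\qquad G_{jj}=\varphi_j-\varphi^T\chi+\chi^TG\chi .
\]
Let $Z_v=\sum_{|\lambda_k-E|\le1}w_k(v)^2/|\lambda_k-z|$. Then
\[
|\chi^TG\chi|\le\|\chi\|^2\Bigl(1+\sum_{v\in B_{r_0+1}(j)}Z_v\Bigr).
\]
W.o.p.\ all these balls have at most $n^{\tau/9}$ vertices. By \eqref{adm}, the last sum is then at most $1$ for all but $n^{1-\tau/4}$ vertices $j$. For the other tame vertices, $G_{jj}=-h(j)+O(n^{-c})$.

\emph{Step 2: anticoncentration on the tree.} Consider the Galton--Watson tree with Poisson$(d)$ offspring, and let $h$ be the value at its root. The Poisson weights $\pi_k$ satisfy $2\sum_k\min(\pi_{2k},\pi_{2k+1})\to1$. Hence we can write the offspring numbers as $D'_v+\alpha_v\xi_v$, where the $\xi_v\in\{0,1\}$ are fair coins independent of the i.i.d.\ pairs $(D'_v,\alpha_v)$, and $\alpha_v\in\{0,1\}$ equals $1$ with probability at least $1/2$.

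Let $\mathcal E$ be the following event, which does not depend on the coins. The root is tame for all values of the coins, and for $1\le r\le r_0$ the tree with all coins equal to $0$ has at least $(d/8)^r$ vertices with $\alpha_v=1$ at depth $r$. Chernoff's bound, applied level by level, together with first moment bounds for the largest degree and the size of the last level, gives $\P(\mathcal E^c)\le e^{-cd}$. We claim that
\begin{equation}\label{tree}
\P(\mathcal E,\ h\in I)\le n^{o(1)}|I|\qquad\text{for every interval with }|I|\ge E^{-r_0}.
\end{equation}

Fix a small $\eps>0$ and an integer $r_1$ with $E^{2r_1}=n^{\eps+o(1)}$. Let $K=\lceil E^{4r_1}\rceil$ and $\Delta_k=E^{-2(k+4)r_1}$. We may assume $|I|\le\Delta_1$. Let $J$ be maximal with $\Delta_J\ge|I|$; it is bounded. For $1\le k\le J$, choose $K$ of the vertices provided by $\mathcal E$ at depth $(k+4)r_1$, and call their coins block $k$. This is possible since $K\le(d/8)^{5r_1}$. Condition on everything except these blocks.

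By the bounds on the slopes, changing a coin of block $k$ from $0$ to $1$ increases $h$ by $n^{o(1)}\Delta_k$, whatever the other coins are. Let $m_k$ be the conditional expectation of $h$ given blocks $1,\dots,k$, so that $m_J=h$. McDiarmid's inequality gives w.o.p.
\[
|m_k-m_{k-1}|\le n^{o(1)}\sqrt K\Delta_k=n^{o(1)}\Delta_{k-1}.
\]
Thus w.o.p.\ $h\in I$ forces $\dist(m_k,I)\le n^{o(1)}\Delta_k$ for all $k$. Given the earlier blocks, the values of block $k$ that satisfy this condition form a union of $n^{o(1)}$ antichains. By Sperner's theorem they have probability at most $n^{o(1)}K^{-1/2}$. Altogether the probability is at most $n^{o(1)}K^{-J/2}\le n^{5\eps+o(1)}|I|$. This proves \eqref{tree}.

\emph{Step 3: counting.} Choose $c_1$ small and cut $[0,1]$ into intervals of length $n^{-c_1}$. Call an interval $I$ \emph{heavy} if the probability that the root is tame and $h\in I$ exceeds twice the bound in \eqref{tree}. The heavy intervals have total probability at most $2\P(\mathcal E^c)$. Breadth-first exploration couples a tame neighbourhood in $\GG$ to the tree with error at most $n^{-1/2}$. For any set $I$, adding an edge changes the number of tame $j$ with $h(j)\in I$ by at most $4E^{2r_0+2}\le n^{1/10}$, so (D) applies to this number. We may therefore take for $\cT$ the tame vertices $j$ that satisfy the conclusion of Step 1 and for which $h(j)$ lies in no heavy interval.
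\end{proof}

\subsection{A sampling lemma}

Put $\omega=n^{-\tau/5}$.

\begin{lemma}\label{lem:sample}
Let $\eta\ge n^{-1+\tau}$. Let $R$ be a deterministic matrix with $\|Re_j\|^2\le1/\eta$ for all $j$ in a set $\cT$ of at least $(1-e^{-cd})n$ indices, and let $F$ be a deterministic subspace of dimension at most two. Let $S$ be a uniformly random set of size $D\in[d/2,\log n]$. Then w.o.p.\ at least half of the elements $j\in S$ lie in $\cT$ and satisfy
\[
|\varphi_j+\zeta R_{jj}|\le\omega\bigl(\sqrt\eta\,\|\varphi\|+|\zeta|\bigr)\qquad\text{for all }\varphi=f-\zeta R\one_S\text{ with }f\in F,\ \zeta\in\C .
\]
\end{lemma}

\begin{proof}
Use independent samples $j_1,\dots,j_D$, and start with $T=\{k:j_k\notin\cT\}$. Since $d^2\gg\log n$, w.o.p.\ $|T|\le D/4$. Condition on $T$ and its samples. The other samples are then uniform in $\cT$.

Let $P_T$ be the orthogonal projection on the span of $F$ and $R\sum_{k\in T}e_{j_k}$, and let $\theta=n^{\tau/4-1/2}$. Enlarge $T$ by the following steps for as long as possible:
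\begin{itemize}
\item add $k\notin T$ if $\|P_Te_{j_k}\|>\theta$;
\item add two distinct indices $k,l\notin T$ if $|R_{j_kj_l}|>\theta\eta^{-1/2}$.
\end{itemize}
Along a prescribed sequence of steps, each step uses new samples. By Markov's inequality it is allowed with conditional probability at most $6n^{-\tau/2}$. There are at most $(2D^2)^m$ sequences of $m$ steps, so w.o.p.\ the process stops after at most $D/8$ steps.

For the final $T$, write $\varphi=\varphi^0-\zeta\sum_{l\notin T}Re_{j_l}$. Then $\varphi^0=P_T\varphi^0$ and $\|\varphi^0\|\le\|\varphi\|+|\zeta|D\eta^{-1/2}$. For $j=j_k$ with $k\notin T$ we get
\[
|\varphi_j+\zeta R_{jj}|\le\theta\bigl(\|\varphi\|+2|\zeta|D\eta^{-1/2}\bigr).
\]
It remains to note that $\theta\le n^{-\tau/4}\sqrt\eta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wegner}}

Fix $0<\delta\le c_1$. Let $\cA'$ be defined like $\cA^+$, but with at most one deleted edge and with $Cn^{-c_1}$ in place of $n^{-c_0}$ in \eqref{close}. We shall prove that, for $\eta\le\ell\le1$,
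\begin{equation}\label{onestep}
\P\bigl(\cA,\ |z+\Sigma|\le n^{-\delta}\ell\bigr)\le n^{-\delta+o(1)}\,\P\bigl(\cA',\ |z+\Sigma|\le C\ell\bigr)+O(n^{-\nu}).
\end{equation}
Iterating at most $1/\delta+1$ times gives
\[
\P(\cA,\ |z+\Sigma|\le\ell)\le n^{\delta+o(1)}\ell\,\P(\cA^+)+O(n^{-\nu}),
\]
with $c_0=c_1/2$. Since $|z+\Sigma|\ge\eta$ and $\delta$ is arbitrarily small, the proposition follows by summing over dyadic $\ell$.

\emph{Step 1: good paths.} Let $\psi=Gu$. Apply Lemma \ref{lem:typ} to $\GG$ and to each $\GG^{(y)}$, choosing the set $\cT^{(y)}$ as a function of $\GG^{(y)}$. Then apply Lemma \ref{lem:sample} to $G^{(y)}$ and the neighbours of $y$, with $F$ spanned by $G^{(y)}u$ and $G^{(y)}e_i$. By the last identity in \eqref{schur}, the following holds w.o.p. For every $y$ with $D_y\ge d/2$, at least $d/4$ neighbours $j$ of $y$ lie in $\cT^{(y)}$ and satisfy
\begin{equation}\label{good}
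\bigl|(Gf)_j+G^{(y)}_{jj}(Gf)_y\bigr|\le\omega\bigl(\sqrt\eta\,\|Gf\|+|(Gf)_y|\bigr)\qquad\text{for }f\in\{u,e_i,e_y\}.
\end{equation}
By exchangeability, the lemma also applies to $G$ and $S\setminus\{i\}$, with $F$ spanned by $Ge_i$. So w.o.p.\ at least $d/4$ vertices $y_0\in S\cap\cT$ satisfy
\begin{equation}\label{start}
|\psi_{y_0}-G_{y_0y_0}|\le\omega(\sqrt\eta\,\|\psi\|+1),\qquad|G_{y_0i}|\le\omega\sqrt\eta\,\|Ge_i\|.
\end{equation}

Consider a graph with these properties that belongs to the event on the left of \eqref{onestep}. By \eqref{ward}, $\eta\|\psi\|^2=\im\Sigma\le\ell$. Let $r\ge0$ be minimal with $(2/E)^{r+1}\le\sqrt\ell$. Then $r=O(\log n/\log d)$, so $(2E)^{-r-1}\ge n^{-o(1)}\sqrt\ell$.

Call $y_0,\dots,y_{r+1}$ a \emph{good path} if $y_0$ is as in \eqref{start} and each step is as in \eqref{good}. There are at least $(d/4)^{r+2}$ good paths. Along each of them, induction on $k$ gives
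\begin{equation}\label{path}
\begin{gathered}
(2E)^{-k-1}\le|\psi_{y_k}|\le(2/E)^{k+1},\qquad |G_{y_ki}|\le2\omega\sqrt\eta\,\|Ge_i\|,\\
|G_{y_ky_k}+1/E|\le1/(2E),\qquad\im G_{y_ky_k}\le Cn^{-c_1}.
\end{gathered}
\end{equation}
The first line follows from \eqref{good} with $f=u$ and $f=e_i$. In fact each step multiplies $|\psi|$ by a factor in $[1/(2E),2/E]$, so the vertices of the path are distinct. For the second line, consider a step from $y$ to $j$ and write $g=G_{yy}$ and $h=G^{(y)}_{jj}$. Then \eqref{good} with $f=e_y$, together with \eqref{schur} and \eqref{ward}, gives
\begin{equation}\label{two}
G_{jy}=-hg+O(\omega),\qquad G_{jj}=h+h^2g+O(\omega),
\end{equation}
and we apply Lemma \ref{lem:typ}(i) to $h$.

\emph{Step 2: deleting the last edge.} Let $y=y_r$, $j=y_{r+1}$ and $Y=(y,j)$. Delete the edge $\{y,j\}$, and denote the resulting quantities by tildes. With $\sigma=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$,
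\[
\wt G=G+G_{\cdot Y}(\sigma-G_{YY})^{-1}G_{Y\cdot},
\]
and the inverse has norm at most $2$. By \eqref{path} and \eqref{ward}, we obtain $\wt\GG\in\cA'$ and $|z+\wt\Sigma|\le C\ell$.

The same formula gives $(\wt Gf)_Y=(1-G_{YY}\sigma)^{-1}(Gf)_Y$. By \eqref{good} and \eqref{two},
\[
(1-G_{YY}\sigma)\binom10=(1+hg)\binom1{-h}+O(\omega),\qquad\psi_Y=\psi_y\binom1{-h}+O(\omega\sqrt\ell).
\]
Taking $f=u$ and $f=e_y$, we find
\[
\wt\psi_y=\frac{\psi_y}{1+hg}+O(\omega\sqrt\ell),\qquad\wt\psi_j=O(\omega\sqrt\ell),\qquad\wt G_{yy}=\frac g{1+hg}+O(\omega).
\]
The resolvent identity reads $\Sigma=\wt\Sigma-\wt\psi_y\psi_j-\wt\psi_j\psi_y$. Therefore
\[
\Sigma=\wt\Sigma+\wt\psi_y^2\,\frac h{1-h\wt G_{yy}}+O(\omega\ell),\qquad |\wt\psi_y|^2\ge n^{-o(1)}\ell,\qquad |h|+|\wt G_{yy}|\le C/E .
\]
Given $\wt\GG$ and $y$, the condition $|z+\Sigma|\le n^{-\delta}\ell$ thus confines $h=G^{(y)}_{jj}$ to a disc of radius $n^{-\delta+o(1)}$. Since $\GG^{(y)}=\wt\GG^{(y)}$, Lemma \ref{lem:typ}(ii) leaves at most $n^{1-\delta+o(1)}$ choices for $j$.

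\emph{Step 3: double counting.} The graph $\GG$ and its good path are determined by $\wt\GG$, the path $y_0,\dots,y_r$, and $j$. Given $\wt\GG$, there are at most $|S|(3d)^r$ choices of $y_0,\dots,y_r$, because these vertices have degree at most $2d+1$. The probability of $\GG$ is at most $2d/n$ times that of $\wt\GG$. Hence \eqref{onestep} holds with the factor
\[
(d/4)^{-r-2}\cdot|S|(3d)^r\cdot n^{1-\delta+o(1)}\cdot\frac{2d}n=n^{-\delta+o(1)}.
\]
This proves the proposition. \qed

\subsection{Proof of Theorem \ref{thm:wegner}}\label{sec:boot}

Suppose first that $z$ is admissible, and write $\cN=\cN(E,\eta)$. By Proposition \ref{prop:lp} with $p=2$, w.o.p.\ each unit eigenvector with $|\lambda-E|\le1$ has mass at least $d^{-C}$ on $\cV$. By \eqref{ward} and Lemma \ref{lem:graph}(i), w.o.p.
\begin{equation}\label{count}
\cN\le d^C\eta\sum_{x\in\cV}|G_{xx}|,\qquad\cN(E,1)\le d^C|\cV^+|\le n^{1-3\tau}.
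\end{equation}
Condition on the neighbours of $x$, and apply \eqref{schur} and Proposition \ref{prop:wegner} to $\GG^{(x)}$. Taking for $\cA$ the set of all graphs gives $\E\cN\le n^{\rho(E)+4\eps}\eta$.

Next take for $\cA$ the event that $\GG^{(x)}$ has at least $s-2$ eigenvalues in $[E-\eta,E+\eta]$. Deleting a vertex or an edge changes this number by at most $2$, so
\[
s\,\P(\cN\ge s)\le n^{\rho(E)+4\eps}\eta\,\P(\cN\ge s-C)+O(n^{-\nu}).
\]
Iterating an arbitrary fixed number of times shows that w.o.p.\ $\cN\le n^{5\eps}(n^{\rho(E)}\eta+1)$.

It remains to show that every $z\in\cD$ is admissible. For $\eta\ge n^{-2\tau}$ this follows from \eqref{count}. Suppose it is known for $\eta\ge\eta_0$. The bound just proved gives w.o.p.\ $\cN(E,\eta)\le n^{1-7\tau/8}\eta$ for $\eta_0\le\eta\le n^{-\tau}$. Let $z\in\cD$ have imaginary part at least $n^{-\tau/4}\eta_0$. Splitting the sum in \eqref{adm} into dyadic ranges of $|\lambda_k-E|$ bounds its left-hand side by
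\[
Cn^{\tau/4-7\tau/8}\log n+Cn^{-2\tau}\le n^{-\tau/2}.
\]
A bounded number of such steps covers $\cD$. Since $\tau$ and $\eps$ are arbitrarily small, the theorem follows. \qed

\section{Delocalization}\label{sec:deloc}

In this section we show that a small local eigenvalue spacing forces delocalization.

\begin{proposition}\label{prop:deloc}
Fix $0<\eps\le\tau$, and let $z\in\cD$ with $\eta\le n^{-1/2}$. The following holds w.o.p. If $\cN(E,\eta)\ge n^\eps$, then every unit eigenvector $w$ with eigenvalue in $[E-\eta,E+\eta]$ satisfies
\[
\|w\|_\infty^2\le\bigl(n^{\beta+3\eps}\eta\bigr)^{1/(1-\beta)}.
\]
\end{proposition}

As in \cite{ESY}, we bound $w(x)$ by bounding $\|G^{(x)}u_x\|$ from below. For this we must exclude cancellations among the columns of $G^{(x)}$. For a matrix $M$ with $n$ columns define
\[
b(M;L,t)=\max_{\dim W\le L}\frac1n\,\#\{i:\dist(Me_i,W)<t\},
\]
where $W$ ranges over complex subspaces. The first lemma is a small ball estimate in the spirit of \cite{Hal}.

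\begin{lemma}\label{lem:ball}
Let $X_1,\dots,X_D$ be i.i.d.\ random vectors with $\P(\dist(X_1,W')<t)\le b$ for all subspaces $W'$ of dimension at most $L$. If $K$ is a positive integer and $\dim W+KD\le L$, then
\[
\P\bigl(\dist(X_1+\dots+X_D,W)<t/2\bigr)\le(b+1/K)^D .
\]
\end{lemma}

\begin{proof}
Take a $D\times K$ array of independent copies $X_{k,l}$, ordered row by row. Realize $X_k$ as $X_{k,l_k}$, with independent uniform indices $l_k$. Call an entry \emph{fresh} if its distance to the span of $W$ and all earlier entries is at least $t$. Let $s_k$ be the number of entries of row $k$ that are not fresh, and let $W_k$ be the span of $W$ and the rows before row $k$.

The event in question implies $\dist(\sum_{m\ge k}X_{m,l_m},W_k)<t/2$ for every $k$. Given the array and $l_{k+1},\dots,l_D$, at most one fresh entry of row $k$ satisfies this condition. Revealing $l_D,\dots,l_1$ in turn bounds the probability by $\E\prod_k\bigl((1+s_k)/K\bigr)$. The conditional mean of $s_k$ given the earlier rows is at most $Kb$, and the claim follows.
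\end{proof}

Proposition \ref{prop:tail} will give $b\le1-d^{-12}$ for the resolvent. The next lemma improves such a bound.

\begin{lemma}\label{lem:boost}
Let $z\in\cD$. Let $t>0$, $b\in[0,1]$ and the integer $k\in[n^c,n^\tau]$ be deterministic. W.o.p.,
\[
b(G;k^2,t)\le b\quad\Longrightarrow\quad b\bigl(G;\sqrt k,\,t/(9k^3)\bigr)\le e^{-d(1-b)/2}+6k^{-1/3}.
\]
\end{lemma}

\begin{proof}
Write $b_1=e^{-d(1-b)/2}$. By \eqref{adm}, w.o.p.\ $\tr|G|\le2n$. Let $\mathcal B$ be the event that this bound holds and the implication fails. Let $X=[k]$, $R=G^{(X)}$ and $U=A_{X^cX}$. Schur's formula gives
\begin{equation}\label{RU}
RU=-G_{X^cX}\,Q,\qquad Q=A_{XX}-z-U^TRU .
\end{equation}
The columns of $G-R$ lie in the span of the vectors $Ge_x$, $x\in X$. So on $\mathcal B$,
\begin{equation}\label{Rgood}
b(R;k^2-k,t)\le b,\qquad\tr|R|\le2n+k/\eta\le3n.
\end{equation}
Let $N_0$ be the number of singular values of $RU$ larger than $t/(3\sqrt k)$. We bound $N_0$ from both sides.

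Condition on a graph $\GG^{(X)}$ satisfying \eqref{Rgood}. The columns of $U$ are then independent, and each has a binomial number $D$ of ones. By Lemma \ref{lem:ball} with $K=k$, a column of $RU$ is at distance less than $t/2$ from the span of the others with probability at most
\[
\E(b+1/k)^D+2n^{-1/2}\le b_1+3d/k .
\]
The remaining columns form a matrix with least singular value at least $t/(2\sqrt k)$. Hence the conditional mean of $N_0$ is at least $(1-b_1)k-3d$. Changing a column changes $N_0$ by at most one, so McDiarmid's inequality gives w.o.p.
\begin{equation}\label{rank}
N_0>(1-b_1)k-2k^{2/3}.
\end{equation}
Moreover, each column $v$ of $U$ satisfies $\E\,v^T|R|v\le Cd^2$. So w.o.p.\ $v^T|R|v\le k$ for all but $k^{2/3}$ columns. By the Cauchy--Schwarz inequality, $Q$ is then the sum of a matrix of norm at most $3k^2$ and a matrix of rank at most $2k^{2/3}$.

The event $\mathcal B$ is invariant under relabelling of the vertices, so given $\mathcal B$ we may regard $X$ as a uniformly random $k$-set. By Chebyshev's inequality, the following has conditional probability at least $1/2$: at least $b_1k+5k^{2/3}$ of the columns $Ge_x$, $x\in X$, are within $t/(9k^3)$ of some subspace of dimension at most $\sqrt k$. In that case $G_{X^cX}$ is the sum of a matrix of norm at most $t/(9k^{5/2})$ and a matrix of rank at most $(1-b_1)k-4k^{2/3}$. By \eqref{RU} and the decomposition of $Q$, this contradicts \eqref{rank}. Hence $\P(\mathcal B)=O(n^{-\nu})$ for every $\nu$.
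\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deloc}]
Let $\theta=\max\{\eta\im G_{xx}:D_x\ge E/2\}$, so that $\theta\le1$. The eigenvalue equation shows that $|w|$ attains its maximum at a vertex of degree at least $E/2$. By \eqref{ward}, $\|w\|_\infty^2\le2\theta$.

Let $k_0=\lfloor n^{\eps/3}\rfloor$, and let $W$ be any subspace of dimension at most $k_0^2$. As $\cN(E,\eta)>k_0^2$, the range of $\Pi_\eta$ contains a unit vector $v\perp W$. The unit vector $\varphi=G^*v/\|G^*v\|$ also lies in this range, and
\[
\dist(Ge_i,W)\ge|(G^*v)_i|\ge|\varphi_i|/(2\eta).
\]
We have $\|(A-E)\varphi\|\le n^{-1/2}$ and $\|\varphi_\cV\|_\infty^2\le2\theta$. By Proposition \ref{prop:tail},
\[
b(G;k_0^2,t)\le1-d^{-12}\qquad\text{for some}\quad t\ge n^{-\beta-o(1)}\theta^{1/2-\beta}/\eta .
\]
We may take $t$ to be a power of two in $[1/n,n]$, and a union bound lets us treat it as deterministic.

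Apply Lemma \ref{lem:boost} fourteen times, with $k_{j+1}=\lfloor k_j^{1/4}\rfloor$. Each application replaces $1-b$ by at least $\frac14\min\{d(1-b),1\}$. After thirteen applications $1-b\ge1/4$, and after the last one
\[
b(G;k_{14}^2,\,2tn^{-2\eps})\le2e^{-d/8}.
\]
The same bound holds for each $G^{(x)}$, with the dimension lowered by one. Condition on $\GG^{(x)}$ and apply Lemma \ref{lem:ball} with $W=0$ and $K=k_{14}$. Since $dE\gg\log n$, we find that w.o.p.\ $\|G^{(x)}u_x\|\ge tn^{-2\eps}$ for all $x$ with $D_x\ge E/2$.

By \eqref{schur} and \eqref{ward}, $\eta\im G_{xx}\le\|G^{(x)}u_x\|^{-2}$. We conclude that
\[
\theta\le n^{4\eps+2\beta+o(1)}\,\eta^2\,\theta^{2\beta-1}.
\]
Solving for $\theta$ proves the proposition.
\end{proof}

\section{Fractional moments and proofs of Theorems \ref{thm:dim} and \ref{thm:loc}}\label{sec:end}

Because the tunnelling amplitudes have heavy tails, the mean of $\im G_{ii}$ can be much larger than its typical value. We therefore use a fractional moment, in the tradition of \cite{AM}.

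\begin{proposition}\label{prop:frac}
Fix $p\in(2a,2)$ and a small $\eps>0$. For $z\in\cD$ let $\Gamma=\eta+n^{-(1-\rho(E))/(p-1)}$. Then
\[
\E\sum_{i\in[n]}\|\Pi_\eta e_i\|^p\le n^{\rho(E)+C\eps}\,\eta^{p/2}\,\Gamma^{1-p/2}.
\]
\end{proposition}

\begin{proof}
Let $\xi$ be a standard complex Gaussian vector. Apply Proposition \ref{prop:lp} to $G\xi$ with $\zeta=z$, and to $\Pi_\eta\xi$ with $\zeta=E$. Take $p$-th powers and average over $\xi$. In the second case the error term can be absorbed, since $\|(A-E)\Pi_\eta e_i\|\le\eta\|\Pi_\eta e_i\|$. With \eqref{ward}, we get w.o.p.
\begin{equation}\label{hilbert}
\sum_i(\im G_{ii})^{p/2}\le d^C\bigl(n\eta^{p/2}+Y\bigr),\qquad\sum_i\|\Pi_\eta e_i\|^p\le d^C\eta^{p/2}Y,
\end{equation}
where $Y=\sum_{x\in\cV}(\im G_{xx})^{p/2}$.

For fixed $m\ge0$ define $\Gamma_m$ by $\Gamma_m^{p/2}=\eta^{p/2}+\E(\im G^{([m])}_{nn})^{p/2}$. Let $R=G^{(x)}$ and
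\[
s=\im(z+u_x^TRu_x)\le\eta+D_x\sum_{i\sim x}\im R_{ii}.
\]
Since $\im G_{xx}=s|G_{xx}|^2$ and $s|G_{xx}|\le1$, we have
\[
(\im G_{xx})^{p/2}\le s^{1-p/2}|G_{xx}|.
\]
Condition on the neighbours of $x\in\cV$. For each neighbour $i$, apply Proposition \ref{prop:wegner} to $\GG^{(x)}$ with $\cA=\{\|Re_i\|\ge t\}$, for which $\cA^+\subset\{\|Re_i\|\ge t/2\}$. Integrate over $t\le1/\eta$ and use Jensen's inequality, noting that $1-p/2\le p/2$. This gives
\begin{equation}\label{EY}
\E Y\le n^{\rho(E)+4\eps}\,\Gamma_1^{1-p/2}.
\end{equation}

Insert \eqref{EY} into the first bound of \eqref{hilbert}, and use $n^{\rho(E)-1}\le\Gamma^{p-1}$. The same argument applies with $m$ vertices deleted, so
\[
(\Gamma_m/\Gamma)^{p/2}\le n^{5\eps}\bigl(1+(\Gamma_{m+1}/\Gamma)^{1-p/2}\bigr).
\]
We have $\Gamma_m/\Gamma\le n^3$ and $(2-p)/p<1$. A large fixed number of iterations therefore gives $\Gamma_1\le n^{C\eps}\Gamma$. The claim follows from \eqref{EY} and the second bound of \eqref{hilbert}.
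\end{proof}

For the remaining proofs, fix $\rho\in(0,1)$ and choose $\kappa$, then $\tau$, small in terms of $\rho$ and $a$. For small $\eps>0$ let
\[
J=\{E>0:|\rho(E)-\rho|\le\eps\}.
\]
By \eqref{location}, with high probability all but $n^{\rho-\eps/2}$ of the eigenvalues $\lambda_k$ with $k\le n^\rho$ lie in $J$. For a given $\eta$, we cover $J$ by at most $E_*/\eta$ deterministic \emph{windows} $[E-\eta,E+\eta]$ with $E\in J$.

\subsection{Proof of Theorem \ref{thm:dim}}

Fix $p\in(2a,2)$, and let $\gamma_p=\bigl(\rho-(1-\rho)/(p-1)\bigr)_+$. Then $\gamma_p\to\gamma$ as $p\downarrow2a$. We claim that, with high probability, all but $n^{\rho-\eps}$ of the eigenvectors $w$ with eigenvalue in $J$ satisfy
\begin{equation}\label{twobounds}
\|w\|_\infty\le n^{-\gamma/2+C\eps},\qquad\|w\|_p\le n^{\gamma_p(1/p-1/2)+C\eps}.
\end{equation}

The first bound is trivial if $\rho\le\beta$. Otherwise take $\eta=n^{-\rho+3\eps}\le n^{-1/2}$. The windows with fewer than $n^\eps$ eigenvalues contain at most $E_*n^{\rho-2\eps}$ eigenvalues in total, and Proposition \ref{prop:deloc} applies to the others.

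For the second bound take $\eta=n^{-\rho}$. By Theorem \ref{thm:wegner}, w.o.p.\ each window contains at most $n^{2\eps}$ eigenvalues. Its eigenvectors satisfy $\|w\|_p^p\le\sum_i\|\Pi_\eta e_i\|^p$. By Proposition \ref{prop:frac}, this sum has mean at most $n^{\gamma_p(1-p/2)+C\eps}$. It exceeds this bound by a factor $n^{4\eps}$ with probability at most $n^{-4\eps}$. So the expected number of exceptions is $O(E_*n^{\rho-2\eps})$, which proves \eqref{twobounds}.

Let $w$ satisfy \eqref{twobounds}, and put $F(s)=\log\|w\|_{1/s}/\log n$ for $s\ge0$. Let $\delta$ denote any quantity that can be made arbitrarily small by taking first $p$ close to $2a$ and then $\eps$ small. By H\"older's inequality, $F$ is convex, nondecreasing and $1$-Lipschitz. The function $F(s)-\gamma(s-1/2)$ vanishes at $s=1/2$, and by \eqref{twobounds} it is at most $\delta$ at $s=0$ and at $s=\beta$. By convexity its absolute value is at most $\delta$ on $[0,\beta]$.

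For $s\ge\beta$, the Lipschitz bound gives
\[
F(s)\le s-\beta+\gamma(\beta-1/2)+\delta .
\]
By Proposition \ref{prop:tail} and \eqref{twobounds}, the vector $w$ has $n^{1-o(1)}$ entries of modulus at least $n^{-\beta+\gamma(\beta-1/2)-\delta}$. This gives the matching lower bound. Finally,
\[
s-\beta+\gamma(\beta-1/2)=\gamma(s-1/2)+(1-\gamma)(s-\beta),
\]
and the theorem follows with $s=1/q$. \qed

\subsection{Proof of Theorem \ref{thm:loc}}

Choose $p\in(2a,2)$ with $\rho<1/p$, and use windows with $\eta=n^{-1/p}$. We choose a constant $c'\in(0,c_0)$ small in terms of $1/p-\rho$ and $\tau$, and then $\eps$ much smaller than $c'$. We first show that for $E\in J$ and any fixed vertex $i$,
\begin{equation}\label{rare}
\P\bigl(\eta\|G\|+\|(Ge_i)_{\cV^+}\|\ge n^{-c'}/2\bigr)\le n^{-c'}.
\end{equation}

If $\eta\|G\|\ge n^{-c'}/4$, there is an eigenvalue within $4n^{c'}\eta$ of $E$. By Theorem \ref{thm:wegner}, this has probability at most $n^{\rho-1/p+c'+C\eps}$.

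For the second term, let $\eta'$ run over the numbers $2^m\eta\le n^{-\tau}$ with $m\ge0$, and let $\bar\eta$ be the largest of them. Then
\[
\|(Ge_i)_{\cV^+}\|\le2\sum_{\eta'}\frac{\|\Pi_{\eta'}e_i\|}{\eta'}+\bigl\|(G(1-\Pi_{\bar\eta})e_i)_{\cV^+}\bigr\|.
\]
Since $\rho(E)<1/p$, the quantity $\Gamma$ at $E+\mathrm i\eta'$ is at most $2\eta'$. Proposition \ref{prop:frac} and exchangeability give
\[
\E\bigl(\|\Pi_{\eta'}e_i\|/\eta'\bigr)^p\le n^{\rho-1+C\eps}(\eta')^{1-p}\le n^{\rho-1/p+C\eps}.
\]
By exchangeability again, the remaining term has mean square at most $\E|\cV^+|/(n\bar\eta^2)\le n^{-\tau}$. Markov's inequality now proves \eqref{rare}.

For $x\in\cV$, let $R=G^{(x)}$ and let $\cV'$ be the set of vertices of degree at least $\frac34E^2$ in $\GG^{(x)}$. Call $x$ \emph{bad} if some neighbour $i$ of $x$ satisfies
\begin{equation}\label{bad}
\eta\|R\|+\|(Re_i)_{\cV'}\|\ge n^{-c'}.
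\end{equation}
By Proposition \ref{prop:lp}, w.o.p.\ $\|Re_i\|\le d^C(1+\|(Re_i)_{\cV'}\|)$. Let $\cA$ be the event that this bound and \eqref{bad} both hold. By \eqref{close}, and since $c'<c_0$, the event $\cA^+$ is contained in the event of \eqref{rare} for $\GG^{(x)}$. Proposition \ref{prop:wegner} yields
\[
\E\sum_{x\in\cV\text{ bad}}\eta|G_{xx}|\le n^{\rho-c'+C\eps}\eta .
\]
Use \eqref{count} and sum over the windows. We find that, with high probability, at most $n^{\rho-c'/2}$ eigenvalues lie in windows for which every $x\in\cV$ is bad.

Let $w$ be a unit eigenvector whose eigenvalue $\lambda$ lies in any other window, and let $x\in\cV$ be a vertex that is not bad. The restriction $w'$ of $w$ to $[n]\setminus\{x\}$ satisfies
\[
w'=(\lambda-z)Rw'-w(x)Ru_x .
\]
Since $\cV\setminus\{x\}\subset\cV'$, we get $\|w_{\cV\setminus\{x\}}\|\le(2+\log n)n^{-c'}=o(1)$. The set $\mathcal W$ of (B) is contained in $\cV$. It must therefore contain $x$, so that $w(x)^2=1/2+o(1)$ and $D_x=(1+o(1))\lambda^2$. Finally, $u_x^Tw=\lambda w(x)$. Hence the scalar product of $w$ with the unit vector $(e_x+u_x/\sqrt{D_x})/\sqrt2$ is $\pm1+o(1)$. \qed

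\end{document}
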